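\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Kwapie\'n's problem and intersection bodies]{A negative solution of Kwapie\'n's problem, and the distance from intersection bodies to polars of zonoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kwapie\'n asked in 1969 whether every Banach space that embeds in $L_p$ for some $p<1$ is isomorphic to a subspace of $L_1$. We show that the answer is negative, even if the embedding in $L_p$ is isometric. For every $0<p<1$, an $N$-dimensional normed subspace of $L_p$ can require distortion of order $\log N$ to embed in $L_1$. This matches the known upper bound. Consequently, the largest Banach--Mazur distance from a convex intersection body in $\R^N$ to the class of polars of zonoids is of order $\log N$.
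\end{abstract}

\maketitle

\section{Introduction}

For a real normed space $X$, let $c_1(X)\in[1,\infty]$ be the least distortion of a linear embedding of $X$ in an $L_1$-space. If $\dim X<\infty$, this is the Banach--Mazur distance from the unit ball of $X$ to the class of polars of zonoids.

The space $L_1$ embeds isometrically in $L_p$ for $0<p<1$. Kwapie\'n \cite{Kw} asked whether, conversely, every Banach subspace of $L_0$ is isomorphic to a subspace of $L_1$. By the theorems of Nikishin and Maurey \cite{Ni,Ma}, all the spaces $L_p$, $0\le p<1$, have the same Banach subspaces up to isomorphism, so the question is the same for each of them. Its counterpart in convex geometry asks whether convex intersection bodies are uniformly isomorphic to polars of zonoids; see \cite{KK2}. Its finite-dimensional form is equivalent to asking whether all norms with efficient sketches embed in $\ell_1$ with bounded distortion \cite{AKR}.

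\subsection*{Previous results}
\begin{itemize}
\item Kalton \cite{Ka2} proved that $X$ embeds in $L_1$ if and only if $\ell_1(X)$ embeds in $L_0$.
\item Koldobsky \cite{Ko1} and Kalton and Koldobsky \cite{KK1} constructed Banach spaces that embed isometrically in $L_p$, $p<1$, but not \emph{isometrically} in $L_1$. To my knowledge, no unbounded lower bound on $c_1$ was known for such spaces.
\item Andoni, Krauthgamer and Razenshteyn \cite[Theorem 1.3]{AKR}, combined with Indyk's sketches \cite{In}, showed that
\begin{equation}\label{eq:AKR}
c_1(X)\le C_pD\log N
\end{equation}
if $X$ is an $N$-dimensional normed space that embeds in $L_p$ with distortion $D$.
\item Kalton and Koldobsky \cite{KK2} proved that a normed space whose unit ball is an intersection body embeds in $L_p$, $0<p<1$, with distortion depending only on $p$.
\item Yaskin \cite{Ya} recently proved that polytopes give no counterexample. If an $N$-dimensional polyhedral space, $N\ge3$, embeds isometrically in $L_p$ with $3-N<p<1$, then it embeds isometrically in $L_1$. In particular, for $N\ge5$ every polytopal intersection body is the polar of a zonotope.
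\end{itemize}

\subsection*{New results}
Beyond polytopes, the conclusion of Yaskin's theorem fails by the largest factor that \eqref{eq:AKR} allows.

\begin{theorem}\label{thm:main}
For every $0<p<1$ there is a closed subspace $X$ of $L_p[0,1]$ with the following properties.
\begin{enumerate}
\item The quasi-norm $\|\cdot\|_p$ satisfies the triangle inequality on $X$, so $X$ is a Banach space.
\item For every $N\ge2$, $X$ has an $N$-dimensional subspace $X_N$ with $c_1(X_N)\ge c_p\log N$, where $c_p>0$ depends only on $p$.
\end{enumerate}
In particular, $X$ is not isomorphic to a subspace of $L_1$.
\end{theorem}

Thus Kwapie\'n's problem has a negative answer, and \eqref{eq:AKR} has the optimal order in $N$, even for $D=1$. By \cite{In}, the norms $X_N$ have sketches of constant size and constant approximation. So the logarithm in \cite[Theorem 1.3]{AKR} is also necessary.

\begin{corollary}
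For $N\ge2$, the supremum over convex intersection bodies $B\subset\R^N$ of the Banach--Mazur distance from $B$ to the class of polars of zonoids lies between $c\log N$ and $C\log N$. The lower bound holds for a convex body that is a $k$-intersection body for every $1\le k<N$.
\end{corollary}

\begin{proof}
The unit ball of an $N$-dimensional subspace of $L_{1/2}$ is a $k$-intersection body for every $1\le k<N$ \cite[Chapter 6]{Ko2}. Hence Theorem~\ref{thm:main} gives the lower bound. The upper bound follows from \cite{KK2} and \eqref{eq:AKR}.
\end{proof}

Section~\ref{sec:short} gives a short, independent counterexample to Kwapie\'n's problem, without the isometric and quantitative conclusions. Sections~\ref{sec:con}--\ref{sec:dist} prove Theorem~\ref{thm:main}.

The space in Theorem~\ref{thm:main} is spanned by infinitely divisible variables with Cauchy-like jumps, whose signs and intensities are driven by a weakly correlated Gaussian field. The correlations hardly affect sparse linear combinations. On certain long combinations they add up over $\log N$ scales. The logarithmic drift of one-sided Cauchy-like variables was used by Kalton \cite{Ka1} to embed the non-locally convex Ribe space in $L_p$. Here the main task is to keep exact convexity. For this we prove a stable version of Langharst's extension \cite{La} of Ball's theorem \cite{Ba} on log-concave functions.

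We write $\|\cdot\|_r$ for $L_r$-norms and $|\cdot|_r$ for $\ell_r$-norms. Constants $c,C>0$, and those implicit in $\asymp$, depend only on their subscripts. The exponent $p\in(0,1)$ is fixed throughout.

\section{A short counterexample}\label{sec:short}

Regard the complex space $L_2(\mathbb T)$ as a real space. Let $e_l(s)=e^{ils}$, and let $S$ be the Riesz projection onto the span of the $e_l$, $l\ge0$. Kolmogorov's theorem gives $\|Sf\|_p\le\kappa\|f\|_1$, with $\kappa=\kappa(p)$. For $j\ge1$ choose an integer $m_j$ and then a number $A_j$ such that
\[
m_j^{-1/2}\le 2^{-j/p}2^{-j},\qquad \kappa m_j^{1/p}\le2^{-j/p}A_j .
\]
Put $\gamma_j(h,r)=2^{-j}\|h\|_2+A_j\|r\|_1$, and define two norms on $L_2(\mathbb T)$:
\[
k_j(f)=\inf_{f=h+r}\gamma_j(h,r),\qquad
\|f\|_{E_j}=\inf_{f=h+r}\big(\|Sh\|_1+\gamma_j(h,r)\big).
\]
Let $E$ be the completion of the $\ell_1$-sum of the normed spaces $E_j$.

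\begin{proposition}
The Banach space $E$ embeds isomorphically in $L_p$, but not in $L_1$.
\end{proposition}

\begin{proof}
Let $s_1,s_2,\dots$ be independent uniform points of $\mathbb T$, and put $Y_j(f)=m_j^{-1}\sum_{i\le m_j}|Sf(s_i)|$. If $f=h+r$, a variance bound for $Y_j(h)$ and Kolmogorov's theorem for $Y_j(r)$ give
\[
\big\|Y_j(f)-\|Sh\|_1\big\|_p^p\le \big(m_j^{-1/2}\|h\|_2\big)^p+m_j\big(\kappa\|r\|_1\big)^p\le 2^{1-j}\gamma_j(h,r)^p .
\]
For a finitely supported sequence $f=(f_j)$ and arbitrary decompositions $f_j=h_j+r_j$, it follows that
\[
\Big\|\sum_jY_j(f_j)-\sum_j\|Sh_j\|_1\Big\|_p\le 2^{1/p}\sum_j\gamma_j(h_j,r_j).
\]
Using nearly optimal decompositions for $\|\cdot\|_{E_j}$, and then for $k_j$, we get
\begin{equation}\label{eq:short}
\|f\|_E\asymp_p\Big\|\sum_jY_j(f_j)\Big\|_p+\sum_jk_j(f_j).
\end{equation}
The first term is the quasi-norm of a linear image of $f$ in $L_p(\ell_1(\mathbb C))$. This space embeds in $L_p$, because $L_1$ does. Each $k_j$ is a multiple of the norm of $L_1(\mu)+L_2(\mu)$, where $\mu$ is a multiple of Haar measure. These spaces embed in $L_1$ with bounded distortion: a standard consequence of \cite{JS} is that $\|f\|_{L_1(\mu)+L_2(\mu)}\asymp\E|\sum\pm f(\omega_i)|$ for a Poisson process $(\omega_i)$ of intensity $\mu$ and independent signs. Hence $E$ embeds in $L_p$.

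Suppose $U:E_j\to L_1$ is linear and $\|f\|_{E_j}\le\|Uf\|_1\le D\|f\|_{E_j}$. Replacing $Uf$ by $Uf-iU(if)$ and $D$ by $2D$, we may assume that $U$ is complex linear. Since $\|f\|_{E_j}\le A_j\|f\|_1$, the operator $U$ is bounded on $L_1(\mathbb T)$. Bounded operators between $L_1$-spaces are regular, so $\{Uf:\|f\|_\infty\le1\}$ has an integrable majorant. By the Riesz representation theorem, $Ue_l(\omega)=\int e_l\,d\mu_\omega$ almost everywhere, for measures $\mu_\omega$ whose norms have an integrable majorant.

For any finite measure $\mu$ on $\mathbb T$, the sequence $|\hat\mu(l)|$ has the same Ces\`aro mean over $l>0$ as over $l<0$. Indeed, the continuous part of $\mu$ is negligible by Wiener's lemma, and the transform of the discrete part is almost periodic. By dominated convergence, $\|Ue_l\|_1$ also has equal means over $l>0$ and $l<0$. But for $l>0$ we have $\|e_{-l}\|_{E_j}\le2^{-j}$, while $Y_j(e_l)=1$ and \eqref{eq:short} give $\|e_l\|_{E_j}\ge c_p$. Therefore $D\ge c_p2^j$, and $c_1(E)=\infty$.
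\end{proof}

\section{The construction}\label{sec:con}

Let $b$ be a positive integer; it will be fixed as an absolute constant in Section~\ref{sec:approx}. Let $Q$ be a power of $2$, sufficiently large in terms of $b$, and put
\[
K=Q^b,\qquad M=K^3,\qquad n=Q^8K^5 .
\]
Then $(n/M)^{1/4}=Q^2\sqrt K$ and $\log n\le Q$. Constants without the subscript $b$ do not depend on $b$.

\subsection{A signed incidence matrix}
Let $\Omega=\mathbb F_n^2$ be the affine plane over the field with $n$ elements. Let $\cL$ be the set of all $Kn$ lines in $K$ fixed directions. Given signs $s_{\ell z}=\pm1$ for $z\in\ell\in\cL$, define $T:\R^\Omega\to\R^{\cL}$ by
\[
(Tx)_\ell=K^{-1/2}\sum_{z\in\ell}s_{\ell z}x_z .
\]
Let $\bar T$ be the same matrix with all signs equal to $1$. The matrix $\Sigma=T^*T$ has diagonal entries $1$. Its other entries have modulus at most $1/K$, and at most $Kn$ of them in each row are nonzero.

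\begin{lemma}\label{lem:T}
For all $x\in\R^\Omega$,
\begin{equation}\label{eq:Tbar}
|\bar Tx|_2\le\min\big(|x|_1,\;2Q^2M^{1/4}|x|_{4/3}\big).
\end{equation}
Moreover, the signs can be chosen so that, for all $\theta\in\R^\Omega$,
\begin{equation}\label{eq:L1}
|T\theta|_1\le C_b\sqrt{\log n}\,\Big(|\theta|_1+\frac{Q}{\sqrt K}\sum_{\ell\in\cL}|\theta\ind_\ell|_2\Big).
\end{equation}
\end{lemma}

\begin{proof}
The columns of $\bar T$ are unit vectors, which gives the first bound in \eqref{eq:Tbar}. For $|\sigma|_2=1$ write
\[
K(\bar T^*\sigma)_z^2=\sum_{\ell\ni z}\sigma_\ell^2+\sum_{\ell,\ell'\ni z,\ \ell\ne\ell'}\sigma_\ell\sigma_{\ell'} .
\]
Two lines meet at most once, so the two sums have $\ell_2(\Omega)$-norms at most $\sqrt{n+1}$ and $K$, respectively. Hence $|\bar T^*\sigma|_4\le2n^{1/4}K^{-1/2}=2Q^2M^{1/4}$. Duality gives the second bound.

Choose the signs independently at random. Let $\sigma\in\{0,\pm1\}^{\cL}$ have $k\ge1$ nonzero entries. Let $d(z)\le K$ be the number of lines of $\supp\sigma$ through $z$, and put
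\[
\zeta_z=d(z)^{-1/2}\sum_{\ell\ni z}\sigma_\ell s_{\ell z},\qquad \zeta_z'=\zeta_z\ind_{\{|\zeta_z|>4\sqrt{\log n}\}},
\]
with $\zeta_z=0$ if $d(z)=0$. The $\zeta_z$ are independent and $\E e^{\zeta_z^2/4}\le2$. Therefore $\E e^{\zeta_z'^2/8}\le1+2n^{-2}$, and
\[
\PP\big(|\zeta'|_2^2>24k\log n\big)\le e^2n^{-3k}.
\]
There are at most $n^{2k}$ such $\sigma$. By a union bound we can fix signs for which $|\zeta'|_2^2\le24k\log n$ for every $k$ and $\sigma$.

Given $\theta$, order the lines by decreasing $r_\ell=|\theta\ind_\ell|_2$. Split them into at most $C_b$ classes, each consisting of the lines with rank in some interval $[Q^j,Q^{j+1})$. If a class $\mathcal A$ has $k$ lines, then $k\max_{\mathcal A}r_\ell\le Q\sum_{\cL}r_\ell$. Choose $\sigma_\ell=\pm1$ with $\sigma_\ell(T\theta)_\ell\ge0$ on $\mathcal A$, and $\sigma_\ell=0$ elsewhere. Since $\sum_zd(z)\theta_z^2=\sum_{\mathcal A}r_\ell^2$,
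\[
\sum_{\ell\in\mathcal A}|(T\theta)_\ell|=\sum_z\sqrt{\frac{d(z)}K}\,\theta_z\zeta_z
\le4\sqrt{\log n}\,|\theta|_1+\Big(\frac{24k\log n}{K}\sum_{\ell\in\mathcal A}r_\ell^2\Big)^{1/2}.
\]
Summing over the classes proves \eqref{eq:L1}.
\end{proof}

We fix such signs.

\subsection{Two L\'evy exponents}
Define a L\'evy measure on $(0,\infty)$ and its symmetric exponent by
\[
\nu(dt)=\frac2{\log K}\Big(\int_0^\infty\frac{s\min(1,(M/s)^{1/3})}{s^2+t^2}\,ds\Big)\frac{dt}{t^2},
\qquad \rho(u)=\int_0^\infty(1-\cos ut)\,\nu(dt).
\]
Recall that $\int_0^\infty\frac{s\cos ut}{s^2+t^2}\,dt=\frac\pi2e^{-s|u|}$. By Tonelli's theorem, $\rho$ is an even $C^1$ function with $\rho(0)=\rho'(0)=0$, and for $u\ne0$,
\begin{equation}\label{eq:rho2}
\rho''(u)=\frac\pi{\log K}\int_0^\infty e^{-s|u|}\min\big(1,(M/s)^{1/3}\big)\,ds\asymp\frac{\min(|u|^{-1},M^{1/3}|u|^{-2/3})}{\log K}.
\end{equation}
On $(0,\infty)$, the function $\rho''(u)$ decreases. The substitution $r=su$ shows that $u\rho''(u)$ increases. Hence, for $t>0$,
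\begin{equation}\label{eq:scale}
\min(1,t^{-1})\le\frac{\rho''(tu)}{\rho''(u)}\le\max(1,t^{-1}),\qquad
\min(t,t^2)\le\frac{\rho(tu)}{\rho(u)}\le\max(t,t^2).
\end{equation}
Monotonicity and integration of \eqref{eq:rho2} also give
\begin{equation}\label{eq:rho}
u^2\rho''(u)\le2\rho(u),\qquad \rho(1)\asymp1,\qquad |\rho'(u)|\le C\log(2+M|u|)\,|u|\rho''(u).
\end{equation}

Next define real functions $\rho_1,\chi$ by
\[
\psi(u)=\int_K^{K^2}(1-e^{iut})\frac{dt}{t^2}=\rho_1(u)-i\chi(u),
\]
and put $\rho_0=\rho-\rho_1$. On $[K,K^2]$ the density of $\nu$ is at least $2t^{-2}\log(M/t)/\log K\ge2t^{-2}$. So $e^{-\rho_0}$ is a characteristic function, and $\rho_0\ge\rho/2$.

Let $\alpha(u)$ denote either $\psi'(u)=-i\int_K^{K^2}e^{iut}\,dt/t$ or $\psi(u)/u$. In both cases
\begin{equation}\label{eq:alpha}
|\alpha(u)|\le\min\Big(\log K,\frac2{K|u|}\Big),\qquad|\alpha(u)+i\log K|\le K^2|u|.
\end{equation}
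Here the bound $2/(K|u|)$ follows from an integration by parts for $\psi'$, and from $|\psi|\le2/K$ for $\psi(u)/u$. Also $|\psi''(u)|\le\min(K^2,2/|u|)$. By \eqref{eq:rho2}, $\rho''(u)\ge c\min(M,|u|^{-1})/\log K$, so
\begin{equation}\label{eq:dom}
|\alpha(u)|^2\le\frac{C\log^3K}{K}\rho''(u),\qquad|\psi''(u)|\le C(\log K)\rho''(u).
\end{equation}

\subsection{The random vector}
Let $g=(g_z)_{z\in\Omega}$ be a centered Gaussian vector with covariance $\Sigma$. Put
\[
w(s)=\frac{\ind_{\{|s|>\sqrt{\log Q}\}}}{\PP(|g_z|>\sqrt{\log Q})},\qquad\tilde w(s)=\sgn(s)w(s),\qquad m=\E\,g_z\tilde w(g_z),\qquad L=m\log K .
\]
Then $0\le w\le Q$, $\E w(g_z)=1$ and $\sqrt{\log Q}\le m\le Q$. In particular,
\begin{equation}\label{eq:L}
c_b(\log n)^{3/2}\le L\le Q^2 .
\end{equation}

Conditionally on $g$, let the variables $\xi_z$, $z\in\Omega$, be independent, each the sum of two independent terms. The first term has characteristic function $e^{-\rho_0}$. The second is $\sgn(g_z)$ times a compound Poisson variable with jump intensity $w(g_z)t^{-2}dt$ on $[K,K^2]$. The vector $\xi$ is symmetric, and its characteristic function is
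\[
\phi(v)=\E e^{-Z(v)},\qquad Z(v)=\sum_z\big[\rho_0(v_z)+w(g_z)\rho_1(v_z)-i\tilde w(g_z)\chi(v_z)\big].
\]
We call $\xi$ the \emph{block} with parameter $Q$. Put
\[
R(v)=\sum_z\rho(v_z),\qquad\|y\|_{(v)}^2=\sum_{z\in\supp v}\rho''(v_z)y_z^2 .
\]
Note that $\operatorname{Re}Z\ge R/2$.

\section{Approximation by a log-concave function}\label{sec:approx}

Each ray from the origin contains a unique $x$ with $R(x)=1$. Let $P$ be the coordinate projection onto $\{z:|x_z|\le1/M\}$, and associate with the ray the convex function
\[
\Phi(v)=R(v)+\tfrac12L^2|TPv|_2^2,\qquad v\in\R^\Omega .
\]
The projection $P$ is held fixed when we differentiate.

\begin{proposition}\label{prop:approx}
There are absolute positive integers $C_0$ and $b$ such that the following holds for all large $Q$. Let $R(x)=1$, $v=tx$ with $t>0$, and $\supp y\subset\supp x$. Put $G=(Q(1+R(v)))^{C_0}$. Then, for $k=0,1,2$,
\begin{equation}\label{eq:approx}
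|\partial_y^k\Phi(v)|\le G\,\|y\|_{(v)}^k,\qquad
\big|\partial_y^k(\phi-e^{-\Phi})(v)\big|\le Q^{-1}G^{-8}\,\|y\|_{(v)}^k .
\end{equation}
\end{proposition}

\begin{proof}
Write $\|y\|=\|y\|_{(v)}$ and $R=R(v)$. Write $A\preceq B$ if $A\le(Q(1+R))^CB$, where $C$ is absolute and \emph{independent of $b$}. By \eqref{eq:scale}, \eqref{eq:rho} and \eqref{eq:L},
\[
t,\ \log n,\ L,\ \|v\|\preceq1,\qquad\|y\|_{(x)}\preceq\|y\| .
\]

\emph{Step 1: bounds for $\Phi$.} Let $P'=I-P$. Since $\|x\|_{(x)}^2\le2$, \eqref{eq:rho2} gives
\[
|P'x|_1+M^{1/3}|Px|_{4/3}^{4/3}\preceq1 .
\]
By H\"older's inequality, with sums over $\supp x$,
\[
|P'y|_1^2\le|P'x|_1\sum_{|x_z|>1/M}\frac{y_z^2}{|x_z|},\qquad
M^{1/2}|Py|_{4/3}^2\le\big(M^{1/3}|Px|_{4/3}^{4/3}\big)^{1/2}\sum_{|x_z|\le1/M}\frac{M^{1/3}y_z^2}{|x_z|^{2/3}} .
\]
Using \eqref{eq:rho2} and then \eqref{eq:Tbar}, we obtain
\begin{equation}\label{eq:local}
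|P'y|_1+M^{1/4}|Py|_{4/3}\preceq\|y\|,\qquad\big|\bar T|y|\big|_2\preceq\|y\| .
\end{equation}
Since $|x_z|\le C$, \eqref{eq:rho} gives $|\partial_yR(v)|\preceq\|v\|\,\|y\|\preceq\|y\|$. Together with \eqref{eq:local}, applied to $y$ and to $v$, this yields $|\partial_y^k\Phi(v)|\preceq\|y\|^k$.

\emph{Step 2: comparison of exponents.} Put $Z_0(v)=R(v)-iL\langle g,Pv\rangle$. Then $\E e^{-Z_0}=e^{-\Phi}$, and $\|\partial_yZ_0\|_4\preceq\|y\|$ by Step 1. The difference $W=Z-Z_0$ equals
\[
\sum_z(w(g_z)-1)\rho_1(v_z)-i\sum_z(\tilde w(g_z)-mg_z)\chi(v_z)-im\big\langle g,\chi(v)-(\log K)Pv\big\rangle,
\]
where $\chi$ acts coordinatewise. We claim that
\begin{equation}\label{eq:W}
\|\partial_yW\|_2\preceq K^{-1/2}\|y\|,\qquad\|W\|_2\preceq K^{-1/2}.
\end{equation}

Let $\beta_z=|\psi'(v_z)y_z|$. By \eqref{eq:alpha} and \eqref{eq:dom}, $\beta_z\le(\log K)|y_z|$ and $|\beta|_2^2\preceq K^{-1}\|y\|^2$. Let $f(s)$ be either $w(s)-1$ or $\tilde w(s)-ms$. In Gaussian $L_2$, this function has norm at most $Q$ and is orthogonal to $1$ and $s$. Its Hermite expansion therefore gives $|\E f(g_z)f(g_{z'})|\le Q^2\Sigma_{zz'}^2$. So the derivatives of the first two sums in $W$ have squared $L_2$-norms at most
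\[
Q^2\big(|\beta|_2^2+K^{-1}|\bar T\beta|_2^2\big)\preceq K^{-1}\|y\|^2 .
\]
The derivative of the third term has $L_2$-norm $m|Td|_2$, where $d_z=\chi'(v_z)y_z-(\log K)(Py)_z$. If $|x_z|\le1/M$, then \eqref{eq:alpha} gives $|d_z|\le t|y_z|/K$. Otherwise $|d_z|\le\beta_z$. By \eqref{eq:local},
\[
|TPd|_2\preceq K^{-1}\|y\|,\qquad|TP'd|_2^2\le|\beta|_2^2+K^{-1}|P'\beta|_1^2\preceq K^{-1}\|y\|^2 .
\]
This proves the first part of \eqref{eq:W}. The second part is the same computation with $y=v$ and with $\psi(u)/u$ in place of $\psi'(u)$.

We have $|e^{-Z}|\le e^{-R/2}$ and $|e^{-Z}-e^{-Z_0}|\le e^{-R/2}|W|$. Hence \eqref{eq:W} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:powers}
\big|\E(\partial_yZ)^ke^{-Z}-\E(\partial_yZ_0)^ke^{-Z_0}\big|\preceq K^{-1/2}e^{-R/2}\|y\|^k,\qquad k=0,1,2.
\end{equation}

\emph{Step 3: the second derivative of the exponent.} We have $\partial_y^2Z_0=\|y\|^2$ and $\partial_y^2Z=\|y\|^2+\sum_zy_z^2\eta_z$, where
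\[
\eta_z=(w(g_z)-1)\rho_1''(v_z)-i\tilde w(g_z)\chi''(v_z).
\]
The variable $\eta_z$ is a mean-zero function of $g_z$, and $\|\eta_z\|_\infty\preceq\rho''(v_z)$ by \eqref{eq:dom}. Put $q_z=(\Sigma Pv)_z$. Then $\langle g,Pv\rangle-q_zg_z$ is independent of $g_z$. By H\"older's inequality and \eqref{eq:local},
\[
|q_z|\le t/M+K^{-1}(Kn)^{1/4}|Pv|_{4/3}\preceq K^{-3/4}(n/M)^{1/4}\preceq K^{-1/4}.
\]
Therefore
\begin{equation}\label{eq:eta}
|\E\eta_ze^{-Z}|\le e^{-R}\big|\E\eta_z(e^{iLq_zg_z}-1)\big|+e^{-R/2}\|\eta_z\|_\infty\|W\|_1\preceq K^{-1/4}e^{-R/2}\rho''(v_z).
\end{equation}

Now $\partial_y^2e^{-Z}=((\partial_yZ)^2-\partial_y^2Z)e^{-Z}$. So \eqref{eq:powers} and \eqref{eq:eta} give
\[
\big|\partial_y^k(\phi-e^{-\Phi})(v)\big|\preceq K^{-1/4}e^{-R/2}\|y\|^k,\qquad k=0,1,2.
\]
Let the integer $C_0$ exceed the exponents implicit here and in Step 1, and fix $b=36C_0+8$. Then $G^9K^{-1/4}e^{-R/2}\le Q^{-1}$ for large $Q$, which proves \eqref{eq:approx}.
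\end{proof}

From now on $b$ is fixed.

\section{Convexity}\label{sec:convex}

Langharst \cite{La}, extending Ball \cite{Ba}, proved that $\big(\int_0^\infty(1-f(tx))t^{-1-p}dt\big)^{1/p}$ is convex in $x$ when $f$ is an integrable log-concave function, positive near $0$, with $\max f=f(0)=1$. Our $\phi$ is only approximately log-concave. We therefore need the following quantitative form of the underlying inequality.

\begin{lemma}\label{lem:1D}
Let $V\in C^2$, $a\in C^1$ and $H\in C^0$ be functions on $(0,\infty)$ such that
\begin{gather*}
\min(t,t^2)\le V\le\max(t,t^2),\qquad0\le V''\le2\max(1,t^{-1}),\\
\min(1,t^{-1})\le H\le\max(1,t^{-1}),\qquad a'^2\le V''H,\qquad\int_0^\infty a\,e^{-V}t^{-p}\,dt=0 .
\end{gather*}
Then $|a(t)|\le C_p(t+t^{-1/2})$, and
\[
\int_0^\infty(H-a^2)e^{-V}t^{1-p}\,dt\ge c_p .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be a random variable with density $f$ proportional to $t^{-p}e^{-V(t)}$. The normalizing constant is $\asymp_p1$, and $f\ge c_p$ on $[1,2]$. We have $|a'|\le\sqrt2\max(1,t^{-1})$ and $\E a(\tau)=0$. Hence $|a(t)|\le C_p(1+t+|\log t|)$, which gives the first claim. The same bounds on $a'$ and $V''$ justify the uses of Fubini's theorem below.

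Put $m_t=\PP(\tau>t)$ and $h_t=\ind_{\{\tau>t\}}-m_t$. Then
\[
a(\tau)=\int_0^\infty h_t\,a'(t)\,dt,\qquad V'(\tau)-\E V'(\tau)=\int_0^\infty h_t\,V''(t)\,dt .
\]
The symmetric kernel $\mathcal K(t,s)=\E[\tau h_th_s]$ is nonnegative. Indeed, $\tilde m_t=\E[\tau\ind_{\{\tau>t\}}]/\E\tau\ge m_t$, and for $t\le s$,
\[
\mathcal K(t,s)/\E\tau=\tilde m_s(1-\tilde m_t)+(\tilde m_t-m_t)(\tilde m_s-m_s).
\]
Integrating the identity $(tf)'=(1-p)f-tV'f$ over $(t,\infty)$ and over $(0,\infty)$ gives $\E[\tau V'(\tau)h_t]=tf(t)$. Therefore
\[
\int_0^\infty\mathcal K(t,s)V''(s)\,ds=tf(t)-\E V'(\tau)\,\E[\tau h_t].
\]
Since $2|a'(t)a'(s)|\le H(t)V''(s)+H(s)V''(t)$,
\[
\E[\tau a(\tau)^2]=\iint\mathcal K(t,s)a'(t)a'(s)\,ds\,dt\le\E[\tau H(\tau)]-\E V'(\tau)\int_0^\infty H(t)\,\E[\tau h_t]\,dt .
\]
By convexity, $V'\ge0$ everywhere and $V'\ge1$ on $[1,2]$, so $\E V'(\tau)\ge c_p$. Also $\E[\tau h_t]\ge0$ and $H(t)\ge1/(1+t)$. So the last integral is at least $\operatorname{Cov}(\tau,\log(1+\tau))$, which is at least $c_p$ because $f\ge c_p$ on $[1,2]$.
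\end{proof}

Take independent blocks $\xi^1,\xi^2,\dots$ with parameters $Q_j=2^{j_0+j}$, realized on $[0,1]$. Let $X$ be the closed linear span in $L_p$ of all their coordinates.

\begin{proposition}\label{prop:norm}
If $j_0$ is large enough in terms of $p$, then $\|\cdot\|_p$ is a norm on $X$.
\end{proposition}

\begin{proof}
It suffices to treat finitely many blocks. For $x=(x_1,\dots,x_J)$ put $\phi(x)=\prod_j\phi_j(x_j)$ and
\[
F(x)=\int_0^\infty(1-\phi(tx))\frac{dt}{t^{1+p}}=\kappa_p\,\E\Big|\sum_j\langle\xi^j,x_j\rangle\Big|^p ,
\]
where $\kappa_p>0$ depends only on $p$. The formula for $Z$ shows that $\phi$ is $C^1$, that $|\phi|<1$ off the origin, and that $\phi$ and $\nabla\phi$ decay exponentially. Where no coordinate of $x$ vanishes, \eqref{eq:scale} also bounds $t|\nabla^2\phi(tx)|$ by a multiple of a decaying exponential in $t$, locally uniformly in $x$. So $F$ is finite, positive and $C^1$ off the origin. It is $C^2$ off the coordinate hyperplanes, where
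\begin{equation}\label{eq:F2}
\partial_y^2F(x)=-\int_0^\infty(\partial_y^2\phi)(tx)\,t^{1-p}\,dt .
\end{equation}
It is enough to show that $\partial_y^2(F^{1/p})(x)\ge0$ at such points $x$. Then $F^{1/p}$ is convex on generic lines, and so everywhere by continuity.

Let $\Phi_j$ be the function associated with the ray through $x_j$, and put $\Phi(v)=\sum_j\Phi_j(v_j)$. Rescale $x$ so that $\Phi(x)=1$, and set
\[
V(t)=\Phi(tx),\qquad a(t)=(\partial_y\Phi)(tx),\qquad H(t)=(\partial_y^2\Phi)(tx).
\]
Adding a multiple of $x$ to $y$ does not change $\partial_y^2(F^{1/p})(x)$, by homogeneity, and it adds a multiple of $V'>0$ to $a$. We may thus assume that $\int a\,e^{-V}t^{-p}dt=0$. We may also assume that $y\ne0$ and, after scaling, that $H(1)=1$. Since $1/p>1$, it suffices to prove $\partial_y^2F(x)\ge0$ for this $y$.

The hypotheses of Lemma~\ref{lem:1D} follow from \eqref{eq:scale}, \eqref{eq:rho} and the convexity of $\Phi$. As $-(\partial_y^2e^{-\Phi})(tx)=(H-a^2)e^{-V}$, the right side of \eqref{eq:F2} would be at least $c_p$ if $\phi$ were replaced by $e^{-\Phi}$.

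To estimate the difference, put $\Delta_j=\phi_j-e^{-\Phi_j}$ and $\Phi^I=\sum_{j\notin I}\Phi_j$. Then
\[
\phi-e^{-\Phi}=\sum_{\varnothing\ne I\subset\{1,\dots,J\}}e^{-\Phi^I}\prod_{j\in I}\Delta_j .
\]
We evaluate everything at $tx$. Let $G_j\ge512$ be the quantity $G$ of Proposition~\ref{prop:approx} for the $j$th block. By Lemma~\ref{lem:1D}, $\lambda=C_p(t+t^{-1/2})$ bounds $|a|$ and $\sqrt H$, and hence also each $\|y_j\|_{(tx_j)}$. By \eqref{eq:approx},
\[
|\partial_y^k\Delta_j|\le Q_j^{-1}G_j^{-8}\lambda^k,\qquad|\partial_y\Phi^I|\le\lambda\Big(1+\sum_{j\in I}G_j\Big),\qquad0\le\partial_y^2\Phi^I\le\lambda^2 .
\]
Moreover $1+V\le(1+\Phi^I)\prod_{j\in I}(1+\Phi_j)$, so $e^{-\Phi^I}\le C(1+V)^{-5}\prod_{j\in I}(2G_j)^5$. Using the product rule and $|I|+2+\sum_{I}G_j\le\prod_{I}4G_j$, we get
\[
\Big|\partial_y^2\Big(e^{-\Phi^I}\prod_{j\in I}\Delta_j\Big)\Big|
\le\frac{C\lambda^2}{(1+V)^5}\prod_{j\in I}\frac{(4G_j)^2(2G_j)^5}{Q_jG_j^8}
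\le\frac{C\lambda^2}{(1+V)^5}\prod_{j\in I}Q_j^{-1}.
\]
The sum of the last products over nonempty $I$ is at most $2^{1-j_0}$, and $\int_0^\infty\lambda^2(1+V)^{-5}t^{1-p}dt\le C_p$. Thus $\partial_y^2F(x)\ge c_p-C_p2^{-j_0}$, with constants independent of $J$. This is positive for large $j_0$.
\end{proof}

\section{The distance from subspaces of $L_1$}\label{sec:dist}

Consider one of the blocks, with the norm $\|x\|=\|\langle\xi,x\rangle\|_p$ on $\R^\Omega$. We first show that
\begin{equation}\label{eq:size}
\|x\|\asymp_p1+L|TPx|_2\qquad\text{if }R(x)=1 .
\end{equation}
Two integrations by parts give $p(1-p)F(x)=\int_0^\infty(\partial_x^2\phi)(tx)\,t^{1-p}dt$, and similarly with $e^{-\Phi}$ in place of $\phi$. Apply \eqref{eq:approx} with $y=x$, noting that $\|x\|_{(tx)}^2\le2\max(1,t^{-1})$ and $G\ge\max(1,t)$. This gives
\[
\Big|F(x)-\int_0^\infty(1-e^{-\Phi(tx)})\frac{dt}{t^{1+p}}\Big|\le\frac{C_p}Q .
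\]
For $t_0=(1+L|TPx|_2)^{-1}$ we have $\Phi(t_0x)\asymp1$. So by \eqref{eq:scale} the integral is $\asymp_pt_0^{-p}$. This proves \eqref{eq:size} when $j_0$ is large.

We apply \eqref{eq:size} to three kinds of vectors. If $R(ue_z)=1$, then $|u|\asymp1$ and $P(ue_z)=0$. Hence
\begin{equation}\label{eq:point}
\|e_z\|\le C_p .
\end{equation}
Next let $y$ equal $\pm1$ on a line $\ell\in\cL$ and $0$ elsewhere. Choose $u>0$ with $R(uy)=n\rho(u)=1$. By \eqref{eq:rho2}, $\rho(s)\asymp M^{1/3}s^{4/3}/\log K$ for $0\le s\le1/M$. Hence $u\le1/M$ and
\[
\|y\|\asymp_pu^{-1}+L|Ty|_2,\qquad u^{-1}\le CM^{1/4}n^{3/4}=\frac{Cn}{Q^2\sqrt K}.
\]
For $y=\sqrt K\,T^*e_\ell$ we have $(Ty)_\ell=n/\sqrt K$. For independent random signs we have $\E|Ty|_2\le\sqrt n$, and $L\sqrt n\le n/(Q^2\sqrt K)$ by \eqref{eq:L}. Therefore
\begin{equation}\label{eq:line}
\|T^*e_\ell\|\ge\frac{c_pLn}K,\qquad\E\Big\|\sum_{z\in\ell}\pm e_z\Big\|\le\frac{C_pn}{Q^2\sqrt K}.
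\end{equation}

Now let $U:\R^\Omega\to L_1$ be linear, with $\|x\|\le\|Ux\|_1\le D\|x\|$. Apply \eqref{eq:L1} to $\theta_z=(Ue_z)(\omega)$ and integrate in $\omega$. By Khintchine's inequality,
\[
\sum_{\ell\in\cL}\|T^*e_\ell\|\le CD\sqrt{\log n}\,\Big(\sum_{z\in\Omega}\|e_z\|+\frac Q{\sqrt K}\sum_{\ell\in\cL}\E\Big\|\sum_{z\in\ell}\pm e_z\Big\|\Big).
\]
There are $n^2$ points and $Kn$ lines. So \eqref{eq:point} and \eqref{eq:line} give
\[
Ln^2\le C_pD\sqrt{\log n}\,\big(n^2+n^2/Q\big).
\]
By \eqref{eq:L}, $D\ge c_p\log n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:norm}. The $j$th block spans a subspace of $X$ of dimension $n_j^2=Q_j^{16+10b}$, and we have just shown that its distortion in $L_1$ is at least $c_p\log n_j$. These dimensions form a geometric sequence. Given $N\ge n_1^2$, let $X_N$ be any $N$-dimensional subspace of $X$ containing the largest block of dimension at most $N$. The finitely many smaller values of $N$ are covered by decreasing $c_p$.
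\end{proof}

\end{document}
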